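\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}\newcommand{\EE}{\mathbb{E}}\newcommand{\FF}{\mathbb{F}}
\newcommand{\El}{\mathcal{L}}\newcommand{\cQ}{\mathcal{Q}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\Op}{\mathrm{Op}}\newcommand{\Res}{\mathrm{Res}}\newcommand{\ad}{\mathrm{ad}}
\def\Re{\mathrm{Re}\,}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title{Nonlinear stability of Rayleigh--B\'enard convection rolls and cells\\ in the infinite three-dimensional layer}
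\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Convection rolls are the basic steady patterns of a fluid heated from below. The parameter region in which they are spectrally stable is known as the Busse balloon. We prove that spectral stability implies nonlinear stability for the three-dimensional Boussinesq equations in an infinite layer with no-slip walls. The result holds for rolls and for centrosymmetric doubly periodic cells. Perturbations need not decay at infinity: it suffices that their averages over discs of radius $R$ are of order $R^{-\sigma}$ for some $\sigma>0$. The initial displacement of the pattern may be unbounded. The main obstacle is the mean flow, which makes the Bloch eigenvalue problem discontinuous at the origin. We resolve this singularity in polar coordinates and follow the solution in two coordinate systems, one of which yields decay and the other regularity.
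\end{abstract}

\section{Introduction}

Consider a fluid in the layer $\Omega=\R^2\times(0,1)$, with coordinates $(x,z)$, that is heated from below. Its velocity $u=(u_h,u_3)\in\R^2\times\R$, its pressure $p$ and the deviation $\theta$ of its temperature from the conduction profile satisfy the Boussinesq equations. For $U=(u,\theta)$ they read
\begin{equation}\label{B}
\partial_tU=\mathsf D\Delta U+\mathsf BU-(u\cdot\nabla)U-\nabla p,\qquad \nabla\cdot u=0,\qquad U|_{\partial\Omega}=0 .
\end{equation}
Here $\mathsf D=\mathrm{diag}(\mathrm{Pr},\mathrm{Pr},\mathrm{Pr},1)$ and $\mathsf BU=(0,0,\mathrm{Pr}\,\mathrm{Ra}\,\theta,u_3)$, the Prandtl and Rayleigh numbers $\mathrm{Pr},\mathrm{Ra}$ are positive, and $\nabla p$ stands for $(\nabla p,0)$. Above a critical Rayleigh number, \eqref{B} has steady solutions that are periodic in one horizontal direction and constant in the other, called \emph{rolls}. It also has doubly periodic steady solutions, or \emph{cells}, such as squares and hexagons.

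The linear stability of these patterns has been studied since the 1960s by expansions and numerical computations~\cite{SLB,Bu,BC}. The outcome for rolls is the Busse balloon, a region of wave numbers and parameters in which no linear instability is found. We ask whether the patterns in this region are stable solutions of the nonlinear problem on the infinite layer. This does not follow from the principle of linearized stability, since translation invariance forces continuous spectrum up to the origin.

We first recall what is known for related problems. Schneider proved diffusive stability of periodic patterns for the Swift--Hohenberg equation~\cite{S96} and for Taylor vortices in an infinite cylinder~\cite{S98}. Uecker~\cite{Ue} treated rolls in the planar Swift--Hohenberg equation. These results concern localized perturbations. For reaction-diffusion systems, phase modulations~\cite{DSSS,JNRZ} have led to much larger classes of data. De Rijk and Sandstede~\cite{RS} allowed planar perturbations that do not decay along a line. Bounded perturbations and bounded modulations were later treated in one dimension~\cite{R,AR}, and doubly periodic waves in two dimensions~\cite{MR}.

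In all these problems the linearization depends smoothly on the Bloch wave vector. For~\eqref{B} this fails. A curved pattern drives a depth-averaged flow, which is divergence free in the plane and therefore acts instantly at a distance. This \emph{mean flow} is well known in the formal theory~\cite{SZ,CN,NPS}, where it accounts for the skewed varicose instability. It makes the Bloch operators discontinuous at the origin, and the linearized evolution has algebraic instead of Gaussian tails. Rigorous work on convection rolls under nonperiodic perturbations has concentrated on the spectrum and on instability~\cite{KW,Mi}. We are not aware of a nonlinear stability theorem for rolls or cells of~\eqref{B} in the infinite three-dimensional layer, even for compactly supported perturbations.

We prove such a theorem for a class of data that is far from localized. Apart from smallness and regularity, we require only that the averages of the perturbation over discs of radius $R$ are $O(R^{-\sigma})$, where $\sigma>0$ is arbitrarily small. The pattern may also be displaced initially by a function whose \emph{gradient} satisfies this condition. The solution then exists globally and converges uniformly to a modulated pattern. Its local wave vector obeys, to leading order, a linear nonlocal diffusion equation, which plays the role of the linearized phase-diffusion and mean-drift equations of~\cite{CN,NPS}.

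The nonlinear argument is built on the key idea of~\cite{RS}: the solution is followed in two coordinate systems. In coordinates that straighten the pattern, the linearization has periodic coefficients and yields decay, but the remainder contains second derivatives and the pressure. In the physical coordinates the equation is semilinear and controls exactly these terms. The new ingredients concern incompressibility. We construct exactly solenoidal modulated patterns, show that the Bloch problem is smooth in polar coordinates, and turn this into bounds on the linear evolution in spaces of nondecaying functions.

Some questions remain open. As in the general results on reaction-diffusion systems above, spectral stability is a hypothesis. For~\eqref{B} it rests on the computations in~\cite{Bu,BC}, and we do not verify it. We also do not treat stress-free walls, where the mean flow is undamped, or the endpoint $\sigma=0$.

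\begin{rem}
Several further devices come from the literature. Straightening the pattern and modulating its wave number go back to~\cite{DSSS,JNRZ}, and separating the critical Bloch modes goes back to~\cite{S96}. The comparison pattern in~\cite{RS} is unmodulated. Since our displacement is unbounded, we compare with a modulated pattern in the physical coordinates, as in~\cite{Z,AR}. We define the phase through a feedback term; a tracking scheme with forcing also appears in the analysis of planar fronts in~\cite{RW}.
\end{rem}

\begin{rem}
The restriction $\sigma>0$ is tied to the mean flow. The pressure acts on long scales through Riesz transforms, which are unbounded on $L^\infty(\R^2)$. Even the Stokes operator in a three-dimensional layer fails to generate an analytic semigroup on bounded solenoidal fields~\cite{vB}. Thus the $L^\infty$-theory of~\cite{R,AR} has no direct counterpart for~\eqref{B}.
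\end{rem}

\section{Main results}

Let either $\Gamma=\ell\Z\times\R$ with $\ell>0$ and $m=1$ (rolls), or let $\Gamma\subset\R^2$ be a lattice and $m=2$ (cells). We fix a smooth steady solution $(U_*,p_*)$ of~\eqref{B} that is invariant under horizontal translations by $\Gamma$, and for which $\partial_1U_*,\dots,\partial_mU_*$ are linearly independent. We assume that it is \emph{centrosymmetric}: $u_{*,h}$ is odd in $x$, and $u_{*,3},\theta_*,p_*$ are even. The classical rolls, squares and hexagons have this symmetry. We write $\cC=(\R^2/\Gamma)\times(0,1)$ for the period cell and $\langle\cdot\rangle$ for the mean over $\cC$. The velocity part of a field $V$ is denoted by $v$. We call $V$ \emph{admissible} if $\nabla\cdot v=0$ and $V|_{\partial\Omega}=0$.

\subsection{Spectral stability}

Linearizing~\eqref{B} gives the differential expression
\[
LV=\mathsf D\Delta V+\mathsf BV-(u_*\cdot\nabla)V-(v\cdot\nabla)U_* .
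\]
Let $\Gamma^*=\{\xi:e^{i\xi\cdot a}=1\text{ for all }a\in\Gamma\}$. With a suitably normalized Haar measure on $\Gamma$, the Bloch transform and its inverse are
\begin{equation}\label{Bloch}
\check V(\xi)(x,z)=\int_\Gamma e^{-i\xi\cdot(x+a)}V(x+a,z)\,da,\qquad V=\int_{\R^2/\Gamma^*}e^{i\xi\cdot x}\check V(\xi)\,d\xi .
\end{equation}
Put $\nabla_\xi=\nabla+i(\xi,0)$, and let $L_\xi$ be $L$ with $\nabla_\xi$ in place of $\nabla$ acting on $V$. For $\xi\notin\Gamma^*$ the resolvent problem on $\cC$ is
\begin{equation}\label{res0}
\lambda V-L_\xi V+\nabla_\xi q=F,\qquad\nabla_\xi\cdot v=0,\qquad V|_{\partial\cC}=0.
\end{equation}
The mean of the constraint is $i\xi\cdot\langle v_h\rangle=0$, which has no limit as $\xi\to0$. We therefore write $\xi=\rho e$ with $\rho\ge0$ and $|e|=1$, and consider
\begin{equation}\label{res}
\begin{gathered}
\lambda V-L_\xi V+\nabla_\xi q+\mu\,(e,0,0)=F,\qquad V|_{\partial\cC}=0,\\
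\nabla_\xi\cdot v=\langle\nabla_\xi\cdot v\rangle,\qquad e\cdot\langle v_h\rangle=0,\qquad\langle q\rangle=0,
\end{gathered}
\end{equation}
for the unknowns $V,q$ and $\mu\in\C$. For $\xi\notin\Gamma^*$ this is~\eqref{res0} with pressure $q+\mu/(i\rho)$. For $\rho=0$ it describes periodic perturbations with no net flux and a free mean pressure gradient in the direction $e$.

Let $\Sigma(\rho,e)$ be the set of $\lambda$ for which~\eqref{res} with $F=0$ has a nontrivial solution. For other $\lambda$ the solution operator $\cR(\lambda)=\cR(\lambda,\rho,e)\colon F\mapsto V$ is compact on $L^2(\cC)$, see \S\ref{s:cons}. It satisfies the resolvent identity, so Riesz projections and algebraic multiplicities are defined as usual. The fields $\partial_jU_*$, $j\le m$, solve the homogeneous problem with $\lambda=\rho=0$.

\begin{defi}
The pattern $U_*$ is \emph{spectrally stable} if the following hold.
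\begin{itemize}
\item[(D1)] $\Sigma(\rho,e)\subset\{\Re\lambda<0\}$ whenever $\rho e\notin\Gamma^*$.
\item[(D2)] For every $e$, the only point of $\Sigma(0,e)$ in $\Re\lambda\ge0$ is $0$, and it has algebraic multiplicity $m$.
\item[(D3)] There is $\kappa>0$ such that $\Re\Sigma(\rho,e)\le-\kappa\rho^2$ for all $e$ and all small $\rho$.
\end{itemize}
\end{defi}

These are the usual conditions of diffusive spectral stability, imposed along each direction of approach to $\xi=0$. For rolls they express nondegenerate stability inside the Busse balloon. In particular, (D3) excludes the Eckhaus, zigzag and skewed varicose instabilities. Lemma~\ref{crit} shows that the $m$ eigenvalues near zero are those of a matrix $-\rho^2d(\rho,e)$, where $d$ is smooth up to $\rho=0$. We put $d_0(\xi)=d(0,\xi/|\xi|)$.

\subsection{Statement of results}

Fix $\sigma\in(0,\frac12)$. We use the weights and norms
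\[
\varpi(x)=R^{\sigma-\frac12}\Big(1+\frac{|x-x_0|^2}{R^2}\Big)^{-\frac{1-\sigma}4},\qquad
\|f\|_j=\sup_{x_0\in\R^2,\,R\ge1}\ \sum_{|\alpha|\le j}\|\varpi\,\partial^\alpha f\|_{L^4(\Omega)},
\]
and write $\|f\|=\|f\|_0$. Functions on $\R^2$ are regarded as independent of $z$. Summing over dyadic annuli shows that $\|\cdot\|$ is equivalent to the Morrey norm
\[
\sup_{x_0\in\R^2,\,R\ge1}R^{\sigma}\Big(R^{-2}\int_{B_R(x_0)\times(0,1)}|f|^4\Big)^{1/4}.
\]
A bounded function has finite norm, for small $\sigma$, if it lies in $L^r$ for some $r<\infty$. The same holds if it decays at any algebraic rate in the distance from a line, which includes the spatial behavior considered in~\cite{RS}. For a time interval $I$ we set
\[
\|f\|_{\FF(I)}=\sup_\varpi\|\varpi f\|_{L^4(I\times\Omega)},\qquad
\|V\|_{\EE(I)}=\|\partial_tV\|_{\FF(I)}+\sum_{|\alpha|\le2}\|\partial^\alpha V\|_{\FF(I)} .
\]

Next we define modulated patterns. By Lemma~\ref{family}, for each $2\times2$ matrix $A$ near the identity there is a deformed steady state of the form
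\begin{equation}\label{pot}
u_h=\partial_zS+\beta(z)\nabla_x^\perp\phi,\qquad u_3=-\nabla_x\cdot S,\qquad\theta=\Theta,\qquad p=P,
\end{equation}
where $S,\phi,\Theta,P$ are smooth functions of $(X,z,A)$, evaluated at $X=Ax$. They are $\Gamma$-invariant in $X$, the function $\phi$ is independent of $z$, and $S,\partial_zS,\Theta$ vanish at $z=0,1$. The function $\beta\in C_c^\infty(0,1)$ is fixed and has integral one.

Let $\gamma\colon\R^2\to\R^m\subset\R^2$ have small gradient, and put
\[
\Phi_\gamma(X)=X-\gamma(X),\qquad X_\gamma=\Phi_\gamma^{-1}.
\]
The \emph{modulated pattern} $M_\gamma$ and its pressure $P_\gamma$ are given by~\eqref{pot} with $X=X_\gamma(x)$ and $A=\nabla X_\gamma(x)$, where all $x$-derivatives are total derivatives. Thus $M_\gamma$ is admissible, $M_0=U_*$, and $M_\gamma$ is an exact steady state if $\gamma$ is affine. We write $\Op(a)$ for the horizontal Fourier multiplier with symbol $a(\xi)$.

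Our first result allows both a modulation and a perturbation. Note that it places no bound on the displacement $g$ itself, which may grow like $|x|^{1-\sigma}$.

\begin{theo}\label{T1}
Assume (D1)--(D3) and let $\sigma\in(0,\frac12)$. There are $C,\varepsilon>0$ with the following property. Let $g\colon\R^2\to\R^m$ and an admissible field $V_0$ satisfy
\[
E_0:=\|\nabla g\|_3+\|V_0\|_2\le\varepsilon .
\]
Then~\eqref{B} has a global solution with $U(0)=M_g+V_0$. It is unique among solutions with $U-M_g\in\EE([0,T])$ and $\nabla(p-P_g)\in\FF([0,T])$ for all $T$. There is a displacement $\gamma(t)\colon\R^2\to\R^m$ such that, for $t\ge0$,
\begin{gather*}
\|\nabla\gamma(t)\|\le CE_0,\qquad\|U(t)-M_{\gamma(t)}\|_{L^\infty}\le CE_0(1+t)^{-\frac12},\\
\|\nabla\gamma(t)\|_{L^\infty}+\|U(t)\circ\Phi_{\gamma(t)}-U_*\|_{L^\infty}\le CE_0(1+t)^{-\frac\sigma2}.
\end{gather*}
Moreover, let $k(t)=\Op(e^{-t|\xi|^2d_0})\nabla g$ be the solution of $\partial_tk=\Op(d_0)\Delta k$ with $k(0)=\nabla g$. Then
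\begin{equation}\label{CN}
\|\nabla\gamma(t)-k(t)\|_{L^\infty}\le CE_0(1+t)^{-\sigma}\log(2+t).
\end{equation}
\end{theo}

Without an initial modulation, the pattern itself is asymptotically stable, and the rates improve.

\begin{theo}\label{T2}
If $g=0$ in Theorem~\ref{T1}, then, for suitable $C,\varepsilon>0$ and all $t\ge0$,
\begin{gather*}
\|U(t)-U_*\|_1\le CE_0,\qquad\|U(t)-U_*\|_{L^\infty}+\|\gamma(t)\|_{L^\infty}\le CE_0(1+t)^{-\frac\sigma2},\\
\|U(t)\circ\Phi_{\gamma(t)}-U_*\|_{L^\infty}\le CE_0(1+t)^{-\frac{1+\sigma}2},\qquad\|U(t)-M_{\gamma(t)}\|_{L^\infty}\le CE_0(1+t)^{-1}.
\end{gather*}
\end{theo}

Section~\ref{s:lin} isolates the critical modes and states the linear estimates, which are proved in Appendix~\ref{app}. Section~\ref{s:it} sets up the iteration in the two coordinate systems, and Section~\ref{s:nl} proves the theorems. Throughout, $a\lesssim b$ means $a\le Cb$ with $C$ depending only on the pattern and on $\sigma$. In particular, $C$ never depends on the weight $\varpi$.

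\section{Critical modes and linear estimates}\label{s:lin}

\subsection{Consequences of spectral assumptions}\label{s:cons}

Fix $j\ge0$, and let a dot denote functions with mean zero. Problem~\eqref{res}, with inhomogeneous constraints, defines an operator
\[
(H^{j+2}\cap H_0^1)(\cC)^4\times\dot H^{j+1}(\cC)\times\C\ \longrightarrow\ H^j(\cC)^4\times\dot H^{j+1}(\cC)\times\C
\]
that depends polynomially on $(\lambda,\rho,e)$. It is a compact perturbation of the invertible Stokes operator on $\cC$, augmented by the identity on $\C$. Hence it is Fredholm of index zero. It follows that
\begin{equation}\label{smooth}
\cR(\lambda,\rho,e)\colon H^j(\cC)\to H^{j+2}(\cC)\quad\text{is smooth in $(\lambda,\rho,e)$ wherever }\lambda\notin\Sigma(\rho,e),
\end{equation}
and this includes $\rho=0$.

\begin{lem}\label{family}
Assume (D2). For $A$ near the identity there is a steady state of the form~\eqref{pot} with the properties listed there. It equals $(U_*,p_*)$ for $A=I$.
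\end{lem}

\begin{proof}
We seek $(Au_h,u_3,\theta,p)$ as a centrosymmetric, $\Gamma$-invariant function of $(X,z)=(Ax,z)$, with $\langle p\rangle=\langle p_*\rangle$. The divergence constraint is then independent of $A$, and the equations depend smoothly on $A$. Their linearization at $A=I$ is Fredholm of index zero on centrosymmetric functions.

An element of its kernel has $\langle v_h\rangle=0$ by parity, so it solves~\eqref{res} with $\lambda=\rho=\mu=0$ and $F=0$. By (D2) it is a combination of the $\partial_jU_*$. These have the opposite parity, so the kernel is trivial. The implicit function theorem and elliptic regularity now give a smooth family of steady states.

The depth average $\bar u_h=\int_0^1u_h\,dz$ is divergence free, and it has mean zero because it is odd. Hence $\bar u_h=\nabla_x^\perp\phi$ for a unique periodic $\phi$ of mean zero. Setting $S=\int_0^z(u_h-\beta\bar u_h)\,dz'$ gives~\eqref{pot} and the boundary conditions.
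\end{proof}

For a time-dependent displacement $\gamma$ we consider the residual
\[
\Res=\mathsf D\Delta M_\gamma+\mathsf BM_\gamma-(u_\gamma\cdot\nabla)M_\gamma-\nabla P_\gamma-\partial_tM_\gamma,
\]
where $u_\gamma$ is the velocity of $M_\gamma$. By the chain rule, $\Res\circ\Phi_\gamma$ is a smooth function of $(X,z)\in\overline{\cC}$, of $\nabla\gamma$, and of
\[
J=(\nabla^2\gamma,\nabla^3\gamma,\nabla^4\gamma,\partial_t\gamma,\nabla\partial_t\gamma,\nabla^2\partial_t\gamma).
\]
It vanishes when $J=0$, because stationary affine displacements give exact solutions.

The linearizations of $\gamma\mapsto M_\gamma$ and $\gamma\mapsto P_\gamma$ at $\gamma=0$ are differential operators $\Op(Q_1)$ and $\Op(P_1)$. Their symbols are polynomials in $\xi$ whose coefficients are smooth functions on $\cC$, and $Q_1(0)=(\partial_1U_*,\dots,\partial_mU_*)$. Put $E=L_\xi Q_1-\nabla_\xi P_1$. Taylor's theorem gives, for small $\nabla\gamma$ and $J$,
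\begin{equation}\label{Res}
\Res\circ\Phi_\gamma=\Op(E)\gamma-\Op(Q_1)\partial_t\gamma+O\big((|\nabla\gamma|+|J|)|J|\big).
\end{equation}
The linear part can involve only $J$. Therefore $E$ contains no terms of degree less than two in $\xi$, and $\rho^{-2}E$ is smooth in $(\rho,e)$.

\begin{lem}\label{crit}
Assume (D2) and (D3). There is $\rho_0>0$, less than a tenth of the distance from $0$ to $\Gamma^*\setminus\{0\}$, and there are smooth functions of $(\rho,e)\in[0,4\rho_0]\times S^1$,
\[
d\in\C^{m\times m},\qquad Q,\widetilde Q\in H^j(\cC)^{4\times m}\ \text{ for all }j,\qquad Q^\ad\colon L^2(\cC)^4\to\C^m,
\]
with the following properties. The Riesz projection for the eigenvalues near $0$ is $\Pi=QQ^\ad$, and $Q^\ad Q=I$. With $\Lambda=-\rho^2d$,
\[
Q=Q_1+\rho^2\widetilde Q,\qquad\cR(\lambda)Q=Q(\lambda-\Lambda)^{-1},
\]
and all eigenvalues of $d$ have real part at least $\kappa$.
\end{lem}

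\begin{proof}
By (D2) and compactness of $S^1$, a small circle about $0$ meets no $\Sigma(0,e)$ and encloses only the point $0$ of these sets. By~\eqref{smooth}, $\Pi=\frac1{2\pi i}\oint\cR(\lambda)\,d\lambda$ is smooth and has rank $m$ for small $\rho$.

Since $M_\gamma$ is admissible, the columns of $Q_1$ satisfy the constraints in~\eqref{res} for $\rho>0$, and by continuity for $\rho=0$. They solve~\eqref{res} with $F=\lambda Q_1-E$, $q=P_1-\langle P_1\rangle$ and $\mu=i\rho\langle P_1\rangle$. Thus $\lambda\cR(\lambda)Q_1=Q_1+\cR(\lambda)E$, and
\[
Q:=\Pi Q_1=Q_1+\frac1{2\pi i}\oint\cR(\lambda)E\,\frac{d\lambda}\lambda .
\]
This defines $\widetilde Q$. For small $\rho$ the columns of $Q$ are a basis of the range of $\Pi$, which defines $Q^\ad$ and $\Lambda$. Further,
\[
Q\Lambda=\frac1{2\pi i}\oint\lambda\cR(\lambda)Q_1\,d\lambda=\Pi E .
\]
Hence $d=-Q^\ad\rho^{-2}E$ is smooth. The bound on its eigenvalues follows from (D3) for $\rho>0$, and by continuity for $\rho=0$.
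\end{proof}

\subsection{Estimates for the linearized evolution}

Let $\cX$ be the space of functions with $\varpi f\in L^4(\Omega)$. It does not depend on $\varpi$, but each weight gives it a different norm.

\begin{prop}\label{stokes}
Let $F\in\cX$ in (a) and (b). Let $F\in L^4(I;\cX)$ in (c), where $I$ has length at most $2$. Consider the problems
\begin{itemize}
\item[(a)] $V+\nabla q=F$, with $\nabla\cdot v=0$ and $v_3|_{\partial\Omega}=0$;
\item[(b)] $\lambda V-\mathsf D\Delta V+\nabla q=F$, with $V$ admissible and $\Re\lambda\ge1$;
\item[(c)] $\partial_tV-\mathsf D\Delta V+\nabla q=F$, with $V$ admissible and $V=0$ at the initial time.
\end{itemize}
Each has a unique solution $(V,\nabla q)$ for which the following quantities lie in the same space as $F$: in all cases $V$ and $\nabla q$; in (b) also $\lambda V,\nabla V,\nabla^2V$; in (c) also $\partial_tV,\nabla V,\nabla^2V$. Their $\varpi$-weighted $L^4$-norms are bounded by a constant times that of $F$, uniformly in $\varpi$ and $\lambda$. Pairs $(V,q)$ that decay rapidly in $x$ are dense in each of these solution classes.
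\end{prop}

Problem (a) defines the Helmholtz projection $\PP F=V$. We let $\El=\PP L$ act on $\PP\cX$, with the admissible fields having two derivatives in $\cX$ as its domain.

Choose a smooth radial cut-off $0\le\chi\le1$ with $\chi=1$ for $|\xi|\le\rho_0/2$ and $\chi=0$ for $|\xi|\ge\rho_0$, and put $\tilde\chi=\chi(\cdot/4)$. A function on $\R^2$ is \emph{band-limited} if its Fourier transform is supported in $|\xi|\le\rho_0$. We define
\begin{gather*}
\cQ=\Op(\tilde\chi Q),\qquad\cQ_2=-\Op(\tilde\chi\widetilde Q)\Delta,\qquad\cA=\Op(\tilde\chi d)\Delta,\qquad\cG(t)=\Op(\tilde\chi e^{t\Lambda}),\\
\cK W=\int e^{i\xi\cdot x}\chi(\xi)Q^\ad(\xi)\check W(\xi)\,d\xi .
\end{gather*}
The function $\cK W$ is band-limited, and $\cQ=\Op(Q_1)+\cQ_2$ on band-limited functions. The operator $\cQ\cK$ has Bloch symbol $\chi\Pi$, so subtracting it from $\El$ moves the critical spectrum to the left.

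\begin{theo}\label{linear}
Assume (D1)--(D3). The following bounds hold for each weight $\varpi$ separately, and hence for $\|\cdot\|$.
\begin{itemize}
\item[(i)] We have $\|\cQ f\|_2\lesssim\|f\|$ and $\|\cK W\|\lesssim\|W\|$. If $\gamma$ is band-limited and $\nabla\gamma\in\cX$, then
\[
\|\cQ_2\gamma\|_2+\|\cA\gamma\|\lesssim\|\nabla^2\gamma\|,\qquad\El\cQ_2\gamma+\PP\,\Op(E)\gamma=\cQ\cA\gamma .
\]
The fields $\cQ f$ and $\cQ_2\gamma$ are admissible.
\item[(ii)] There is $c>0$ such that $\|e^{t(\El-\cQ\cK)}W\|\lesssim e^{-ct}\|W\|$ for $W\in\PP\cX$ and $t\ge0$.
\item[(iii)] For $j=0,1,2$ and $t\ge0$, we have $\|\nabla^j\cG(t)f\|\lesssim(1+t)^{-j/2}\|f\|$. For $j=0,1$,
\[
\big\|\nabla^j\big(\cG(t)\Op(\chi)-\Op(e^{-t|\xi|^2d_0})\big)f\big\|\lesssim(1+t)^{-(j+1)/2}\|f\|_1 .
\]
\end{itemize}
\end{theo}

\section{Nonlinear iteration scheme}\label{s:it}

We begin with some properties of the norms. Write $I_n=[n,n+1]$. All derivatives of $\varpi$ are bounded by multiples of $\varpi$, and $\varpi(x)\lesssim(1+|x-y|)^{1/2}\varpi(y)$. The Sobolev, trace and Bernstein inequalities therefore give
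\begin{equation}\label{emb}
\|f\|_{L^\infty}\lesssim\|f\|_1,\qquad\sup_{I_n}\|V\|_1\lesssim\|V\|_{\EE(I_n)},\qquad\|\nabla^jh\|+\|\nabla^jh\|_{L^\infty}\le C_j\|h\|,
\end{equation}
where $h$ is band-limited. For $f$ on $\R^2$ and $R\ge1$ we also have
\begin{equation}\label{GN}
\|f\|_{L^\infty}\lesssim R^{-\sigma}\big(\|f\|+R\|\nabla f\|\big).
\end{equation}
Indeed, the average of $f$ over $B_R(x_0)$ is $O(R^{-\sigma}\|f\|)$. By Poincar\'e's inequality, the averages over $B_{2^j}(x_0)$ and $B_{2^{j+1}}(x_0)$ differ by $O(2^{j(1-\sigma)}\|\nabla f\|)$. By Morrey's inequality, $f(x_0)$ differs from the average over $B_1(x_0)$ by $O(\|\nabla f\|)$.

Finally, let $|\nabla\gamma|\le\frac12$. Then $\Phi_\gamma$ is bi-Lipschitz, and composing a weight with it gives a function comparable to another weight with the same $R$. So composition with $\Phi_\gamma^{\pm1}$ preserves $\|\cdot\|$ up to a constant. The same holds for $\FF(I_n)$ if $|\partial_t\gamma|\le1$.

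\subsection{Perturbation equations}

Let $U$ solve~\eqref{B}, and let $\gamma(t)$ be band-limited with small $\|\nabla\gamma\|$ and $\|\partial_t\gamma\|$. By~\eqref{emb},
\begin{equation}\label{J}
\|J\|+\|J\|_{L^\infty}\lesssim\|\nabla^2\gamma\|+\|\partial_t\gamma\| .
\end{equation}
In the \emph{physical coordinates}, the admissible field $V=U-M_\gamma$ and the pressure $q=p-P_\gamma$ satisfy the semilinear system
\begin{equation}\label{phys}
\partial_tV-\mathsf D\Delta V+\nabla q=\mathsf BV-(u_\gamma\cdot\nabla)V-(v\cdot\nabla)M_\gamma-(v\cdot\nabla)V+\Res .
\end{equation}

In the \emph{straightened coordinates} we use the Piola transform. If $V=(v_h,v_3,\vartheta)$, we set
\[
\mathcal T_\gamma V=\Big(\det(\nabla\Phi_\gamma)(\nabla\Phi_\gamma)^{-1}\,v_h\circ\Phi_\gamma,\ \det(\nabla\Phi_\gamma)\,v_3\circ\Phi_\gamma,\ \vartheta\circ\Phi_\gamma\Big).
\]
This multiplies the divergence by $\det(\nabla\Phi_\gamma)$, so $\widetilde V=\mathcal T_\gamma V$ is again admissible. We have $\widetilde V=(I+O(|\nabla\gamma|))\,V\circ\Phi_\gamma$. Moreover, $M_\gamma\circ\Phi_\gamma-U_*$ and $(\nabla M_\gamma)\circ\Phi_\gamma-\nabla U_*$ are $O(|\nabla\gamma|+|J|)$. The chain rule, \eqref{phys} and~\eqref{Res} therefore give
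\begin{equation}\label{straight}
\partial_t\widetilde V=L\widetilde V-\nabla(q\circ\Phi_\gamma)+\Op(E)\gamma-\Op(Q_1)\partial_t\gamma+\mathcal N,
\end{equation}
where
\begin{equation}\label{N}
|\mathcal N|\lesssim\big(|\nabla\gamma|+|J|+|V\circ\Phi_\gamma|\big)\Big(|J|+\big(|V|+|\nabla V|+|\nabla^2V|+|\partial_tV|+|\nabla q|\big)\circ\Phi_\gamma\Big).
\end{equation}

We remove the part of $\widetilde V$ that is determined by $\nabla^2\gamma$, and put
\begin{equation}\label{W}
W=\mathcal T_\gamma(U-M_\gamma)-\cQ_2\gamma .
\end{equation}
Applying $\PP$ to~\eqref{straight} and using Theorem~\ref{linear}(i), we obtain
\[
\partial_tW=\El W-\cQ(\partial_t\gamma-\cA\gamma)+\PP\mathcal N .
\]
So far $\gamma$ was arbitrary. We now \emph{define} it by
\begin{equation}\label{gamma}
\partial_t\gamma=\cA\gamma+\cK W,\qquad\gamma(0)=\Op(\chi)g,
\end{equation}
with $W$ given by~\eqref{W}. All these operators preserve real functions, since conjugation of~\eqref{res0} corresponds to $\xi\mapsto-\xi$. With this choice,
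\begin{equation}\label{Weq}
\partial_tW=(\El-\cQ\cK)W+\PP\mathcal N .
\end{equation}

The initial data satisfy
\begin{equation}\label{init}
\|\nabla\gamma(0)\|+\|V(0)\|_2+\|W(0)\|\lesssim E_0 .
\end{equation}
To see this, note that $\|g-\gamma(0)\|\lesssim\|\nabla g\|$ and $|X_g-X_{\gamma(0)}|\le2|g-\gamma(0)|\circ X_g$. Also $\|M_g-U_*\circ X_g\|_2\lesssim\|\nabla g\|_3$, and likewise for $\gamma(0)$. Hence $\|M_g-M_{\gamma(0)}\|_2\lesssim E_0$, which gives~\eqref{init}.

The next lemma constructs $U$ and $\gamma$ one time step at a time.

\begin{lem}\label{step}
There is $\delta_0>0$ such that the following holds. Let $\gamma_n$ be band-limited with $\|\nabla\gamma_n\|\le\delta_0$. Let $Y_n\in\EE(I_n)$ be admissible, with $a:=\|Y_n\|_{\EE(I_n)}+\|\nabla^2\gamma_n\|\le\delta_0$. Then~\eqref{B} and the differential equation in~\eqref{gamma} have solutions on $I_n$ with $U(n)=M_{\gamma_n}+Y_n(n)$ and $\gamma(n)=\gamma_n$. They satisfy
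\[
\sup_{I_n}\big(\|\gamma-\gamma_n\|+\|\partial_t\gamma\|\big)+\|V\|_{\EE(I_n)}+\|\nabla q\|_{\FF(I_n)}\lesssim a .
\]
\end{lem}

\begin{proof}
The field $Y=U-M_{\gamma_n}$ must solve~\eqref{phys} with $\gamma\equiv\gamma_n$, and then $\|\Res\|\lesssim a$. The linear terms on the right of~\eqref{phys} are of at most first order and have bounded coefficients. They can be added to problem (c) of Proposition~\ref{stokes} by iterating over short time intervals. By~\eqref{emb}, the quadratic term is a bounded bilinear map from $\EE(I_n)\times\EE(I_n)$ to $\FF(I_n)$. The contraction principle, applied to $Y-Y_n$, yields a solution with $\|Y\|_{\EE(I_n)}+\|\nabla(p-P_{\gamma_n})\|_{\FF(I_n)}\lesssim a$.

Given $U$, equation~\eqref{gamma} is an ordinary differential equation for $\gamma-\gamma_n$ in the Banach space of band-limited functions with norm $\|\cdot\|$. Its right-hand side is continuous in $t$ and is $O(a)$ at $\gamma=\gamma_n$. It is uniformly Lipschitz near $\gamma_n$ for three reasons: $\nabla M_{\gamma_n}$ is bounded; $M_\gamma\circ\Phi_\gamma$ is a smooth function of $\nabla\gamma$ and $\nabla^2\gamma$; and
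\[
\|Y\circ\Phi_\gamma-Y\circ\Phi_{\gamma'}\|\lesssim\|Y\|_1\|\gamma-\gamma'\|_{L^\infty}\lesssim\|Y\|_1\|\gamma-\gamma'\| .
\]
Thus $\gamma$ exists on $I_n$ and obeys the stated bound. The bounds on $V=Y+M_{\gamma_n}-M_\gamma$ and on $\nabla q$ follow from~\eqref{emb}.
\end{proof}

For $n=0$ we take $Y_0\equiv V(0)$. For $n\ge1$ we take $Y_n(t)=V(2n-t)$, the reflection of the solution from the previous step. The uniqueness claimed in Theorem~\ref{T1} follows by applying Proposition~\ref{stokes}(c) to the difference of two solutions on short intervals.

\subsection{Integral formulation and control of derivatives}

Duhamel's formula turns~\eqref{Weq} and~\eqref{gamma} into
\begin{align}
W(t)&=e^{t(\El-\cQ\cK)}W(0)+\int_0^te^{(t-s)(\El-\cQ\cK)}\PP\mathcal N(s)\,ds,\label{DW}\\
\nabla\gamma(t)&=\cG(t)\nabla\gamma(0)+\int_0^t\nabla\cG(t-s)\cK W(s)\,ds.\label{Dg}
\end{align}
We use~\eqref{DW} only to bound $W$ itself, whereas $\mathcal N$ contains $\nabla^2V$, $\partial_tV$ and $\nabla q$. These are controlled in the physical coordinates. Put
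\[
y_n=\|V\|_{\EE(I_n)}+\|\nabla q\|_{\FF(I_n)} .
\]

\begin{lem}\label{reg}
Let $n\ge1$, and suppose that $\|\nabla\gamma\|$, $\|\partial_t\gamma\|$ and $\|V\|_1$ are sufficiently small on $[n-1,n+1]$. Then
\[
y_n\le\tfrac16(y_{n-1}+y_n)+C\sup_{[n-1,n+1]}\big(\|V\|+\|\nabla^2\gamma\|+\|\partial_t\gamma\|\big).
\]
\end{lem}

\begin{proof}
Multiply~\eqref{phys} by a Lipschitz function of time that vanishes at $n-1$ and equals one on $I_n$. By~\eqref{emb} and~\eqref{Res}, the resulting right-hand side is pointwise $O(|V|+|\nabla V|+|J\circ X_\gamma|)$. Apply Proposition~\ref{stokes}(c) and~\eqref{J}. Then use
\[
\|\varpi\nabla V\|_{L^4}\le\delta\|\varpi\nabla^2V\|_{L^4}+C_\delta\|\varpi V\|_{L^4}
\]
with a small $\delta>0$, and take the supremum over the weights.
\end{proof}

\begin{rem}
Neither coordinate system suffices for our estimates. The coefficients of~\eqref{phys} are evaluated at $X_\gamma(x)$ and are not close to periodic ones when $\gamma$ is large, so Theorem~\ref{linear} does not apply to it. Equation~\eqref{straight} has the right linear part, but its remainder is of the same order as the principal part.
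\end{rem}

\section{Nonlinear stability analysis}\label{s:nl}

\begin{proof}[Proof of Theorem~\ref{T1}]
We treat both theorems together as far as possible. Let $\iota=0$ in general, and let $\iota=1$ for the case $g=0$ of Theorem~\ref{T2}. If $U$ and $\gamma$ exist on $[0,N]$ for an integer $N\ge1$, define
\[
\eta(N)=\max_{0\le n<N}\Big[(1+n)^{\frac\iota2}\sup_{I_n}\|\nabla\gamma\|+(1+n)^{\frac{1+\iota}2}\Big(y_n+\sup_{I_n}\big(\|\nabla^2\gamma\|+\|\partial_t\gamma\|\big)\Big)\Big].
\]
By~\eqref{init} and Lemma~\ref{step}, there is $C_1\ge1$ such that $\eta(1)\le C_1E_0$. Moreover, whenever $\eta(N)$ is small, the solution extends to $[0,N+1]$ and $\eta(N+1)\le C_1\eta(N)$. We will show that there are $\delta_1>0$ and $C_2\ge C_1$, independent of $N$, such that
\begin{equation}\label{key}
\eta(N)\le\delta_1\quad\Longrightarrow\quad\eta(N)\le C_2\big(E_0+\eta(N)^2\big).
\end{equation}
Granting this, suppose $\eta(N)\le2C_2E_0$. Then $\eta(N+1)\le2C_1C_2E_0$, and for small $E_0$ the implication~\eqref{key} improves this to $\eta(N+1)\le2C_2E_0$. By induction, the solution is global and $\eta(N)\le2C_2E_0$ for all $N$.

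To prove~\eqref{key}, write $\eta=\eta(N)$ and $b=E_0+\eta^2$, and let $t\le N$. We start in the straightened coordinates. Inequality~\eqref{GN} with $R=\sqrt{1+t}$ gives
\begin{equation}\label{sup}
\|\nabla\gamma(t)\|_{L^\infty}\lesssim\eta\,(1+t)^{-\frac{\iota+\sigma}2}.
\end{equation}
By~\eqref{emb} and~\eqref{J}, the functions $J$ and $V$ are uniformly $O(\eta(1+t)^{-(1+\iota)/2})$, which is smaller. Hence~\eqref{N} yields
\[
\|\mathcal N\|_{\FF(I_n)}\lesssim\eta^2(1+n)^{-\frac{1+\sigma}2-\iota},\qquad0\le n<N.
\]
We insert this into~\eqref{DW}. For a fixed weight, we use Theorem~\ref{linear}(ii) and H\"older's inequality on each $I_n$, and then take the supremum over the weights. This gives
\begin{equation}\label{West}
\|W(t)\|\lesssim b\,(1+t)^{-\frac{1+\sigma}2-\iota}.
\end{equation}

Next we estimate the displacement. Let $H(t)=\int_0^t\cG(t-s)\cK W(s)\,ds$. By Theorem~\ref{linear}(i), (iii) and~\eqref{West},
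\[
\|\nabla^jH(t)\|\lesssim b\int_0^t(1+t-s)^{-\frac j2}(1+s)^{-\frac{1+\sigma}2-\iota}\,ds,\qquad j=0,1,2.
\]
We split the integral at $t/2$. For $\iota=0$ we find
\begin{equation}\label{H0}
\|\nabla H(t)\|\lesssim b\,(1+t)^{-\frac\sigma2},\qquad\|\nabla^2H(t)\|\lesssim b\,(1+t)^{-\frac{1+\sigma}2}\log(2+t),
\end{equation}
and the logarithm is absorbed by $(1+t)^{-\sigma/2}$. The first term in~\eqref{Dg} is $O(E_0)$, and its gradient is $O(E_0(1+t)^{-1/2})$. For $\iota=1$ we have $\gamma=H$ and
\begin{equation}\label{H1}
\|\nabla^j\gamma(t)\|\lesssim b\,(1+t)^{-\frac j2},\qquad j=0,1,2.
\end{equation}
In both cases, therefore,
\[
\|\nabla\gamma(t)\|\lesssim b\,(1+t)^{-\frac\iota2},\qquad\|\nabla^2\gamma(t)\|\lesssim b\,(1+t)^{-\frac{1+\iota}2}.
\]
Equations~\eqref{gamma} and~\eqref{W} then give
\[
\|\partial_t\gamma(t)\|+\|V(t)\|\lesssim\|\nabla^2\gamma(t)\|+\|W(t)\|\lesssim b\,(1+t)^{-\frac{1+\iota}2}.
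\]

It remains to bound $y_n$, for which we pass to the physical coordinates. Let $y^*=\max_{n<N}(1+n)^{(1+\iota)/2}y_n$. We have $y_0\lesssim E_0$, and $(1+n)/n\le2$ for $n\ge1$. Lemma~\ref{reg} and the preceding bounds thus give $y^*\le\frac12y^*+Cb$. This proves~\eqref{key}.

We now have $\eta\lesssim E_0$ and $b\lesssim E_0$ for all times. The bound on $U-M_\gamma=V$ follows from~\eqref{emb}, and the bound on $\|\nabla\gamma\|_{L^\infty}$ is~\eqref{sup}. Moreover,
\begin{equation}\label{last}
\|U\circ\Phi_\gamma-U_*\|_{L^\infty}\lesssim\|V\|_{L^\infty}+\|\nabla\gamma\|_{L^\infty}+\|\nabla^2\gamma\|_{L^\infty}\lesssim E_0(1+t)^{-\frac{\iota+\sigma}2}.
\end{equation}
Finally, put $f=\nabla\gamma(t)-k(t)$. By~\eqref{Dg}, \eqref{H0} and the second bound in Theorem~\ref{linear}(iii),
\[
\|f\|+\sqrt{1+t}\,\|\nabla f\|\lesssim E_0(1+t)^{-\frac\sigma2}\log(2+t).
\]
Inequality~\eqref{GN} with $R=\sqrt{1+t}$ gives~\eqref{CN}.
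\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We use the preceding proof with $\iota=1$. It gives $\|V(t)\|_1\lesssim E_0(1+t)^{-1}$, as well as~\eqref{last}. By~\eqref{H1} and~\eqref{GN}, we have $\|\gamma(t)\|\lesssim E_0$ and $\|\gamma(t)\|_{L^\infty}\lesssim E_0(1+t)^{-\sigma/2}$. Since $\gamma$ is band-limited,
\[
\|M_\gamma-U_*\|_1\lesssim\|\gamma\|,\qquad\|M_\gamma-U_*\|_{L^\infty}\lesssim\|\gamma\|_{L^\infty}.
\]
The remaining claims follow from $U-U_*=V+(M_\gamma-U_*)$.
\end{proof}

\begin{rem}
The rate $t^{-\sigma/2}$ for $\nabla\gamma$ in Theorem~\ref{T1} is sharp. Let $g$ be small and smooth, and let it agree outside a disc with a nonzero function that is homogeneous of degree $1-\sigma$. By scaling, $k(t)$ is the sum of a nonzero self-similar solution $t^{-\sigma/2}k_\infty(x/\sqrt t)$ and of the solution with a compactly supported datum in $L^4$. The latter is uniformly $O(t^{-1/4})$. By~\eqref{CN}, $\|\nabla\gamma(t)\|_{L^\infty}$ is then of exact order $t^{-\sigma/2}$. For strongly localized data one expects faster decay than Theorem~\ref{T2} provides.
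\end{rem}

\appendix
\section{Proof of the linear estimates}\label{app}

\subsection{Approach}

A symbol that is smooth in the polar coordinates $(\rho,e)$ has a kernel of size $|x|^{-2}$. This is just enough for boundedness with the weights $\varpi$. We prove this first for Fourier multipliers and then for Bloch multipliers. For the Stokes operator, we obtain the required symbol bounds from the unweighted theory by deforming the horizontal coordinates.

\subsection{Bounds on multipliers}

We say that an operator-valued symbol $a$ satisfies the \emph{Mikhlin condition} with constant $K$ if
\[
\|\partial^\alpha a(\xi)\|\le K|\xi|^{-|\alpha|},\qquad\xi\ne0,\quad|\alpha|\le3 .
\]
This holds for compactly supported symbols that are smooth in $(\rho,e)$ up to $\rho=0$. For symbols acting between Hilbert spaces, it implies that $\Op(a)$ is bounded on $L^4$ with norm $O(K)$, see~\cite[Theorem~6.1.6]{BL}.

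\begin{lem}\label{weights}
Let $B_1,B_2$ be reflexive Banach spaces. Suppose that $a$ satisfies the Mikhlin condition with constant $K$, and that $\Op(a)\colon L^4(\R^2;B_1)\to L^4(\R^2;B_2)$ has norm at most $K$. Then $\|\varpi\,\Op(a)f\|_{L^4}\lesssim K\|\varpi f\|_{L^4}$.
\end{lem}

\begin{proof}
By a limiting argument, we may replace $a$ by $(\chi(\delta\xi)-\chi(\xi/\delta))a$, as long as the bounds do not depend on $\delta$. Call the resulting operator $T$. A dyadic decomposition in $\xi$ and three integrations by parts show that its kernel is bounded by $CK|x|^{-2}$.

Put $\nu=(1-\sigma)/2<\frac12$. The operator $|x|^{-\nu}T|x|^{\nu}-T$ has a kernel bounded by
\[
CK\,\big|1-(|y|/|x|)^{\nu}\big|\,|x-y|^{-2}.
\]
Stein's lemma~\cite{St} states that this positive kernel defines a bounded operator on $L^4(\R^2)$ when $-\frac32<\nu<\frac12$. So $T$ is bounded with each of the weights $1$ and $|x|^{-\nu}$. Splitting $f$ at $|x|=1$ gives boundedness with the weight $\min\{1,|x|^{-\nu}\}$. The kernel bound and the $L^4$-norm are invariant under translations and dilations, so the result holds uniformly for all $\varpi$.
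\end{proof}

\begin{lem}\label{blochmult}
Let $a(\xi)$ map $L^2(\cC)$ to $H^2(\cC)$, and satisfy the Mikhlin condition with constant $K$. Suppose that $a$ is supported in a fixed disc of radius $4\rho_0$. Then $Tf=\int e^{i\xi\cdot x}a(\xi)\check f(\xi)\,d\xi$ satisfies $\|\varpi Tf\|_{L^4}\lesssim K\|\varpi f\|_{L^4}$.
\end{lem}

\begin{proof}
Choose $\hat\psi\in C_c^\infty(\R^2)$ equal to one on the disc, and put $\psi(y)=\int e^{i\xi\cdot y}\hat\psi(\xi)\,d\xi$. Define $F(y)=\int e^{i\xi\cdot y}\hat\psi(\xi)\check f(\xi)\,d\xi\in L^2(\cC)$. By~\eqref{Bloch},
\[
F(y)(x,z)=\int_\Gamma\psi(y-x-a')f(x+a',z)\,da' .
\]
Since $\psi$ is a Schwartz function, H\"older's inequality gives
\[
\|F(y)\|_{L^2(\cC)}^4\lesssim\int_\Omega(1+|y-x|)^{-8}|f(x,z)|^4\,dx\,dz .
\]
Hence $\|\varpi F\|_{L^4(\R^2;L^2(\cC))}\lesssim\|\varpi f\|_{L^4}$. Lemma~\ref{weights} bounds $G=\Op(a)F$ in the weighted space $L^4(\R^2;H^2(\cC))$. Finally, $Tf(x,z)=G(x)(x,z)$, and $H^2(\cC)\subset C(\overline\cC)$.
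\end{proof}

\subsection{Proof of Proposition~\ref{stokes}}

With $L^4(\Omega)$ in place of $\cX$, existence, uniqueness and the estimates are known. Problem (a) is the Helmholtz decomposition in a layer~\cite{My}. Problem (b) is the Stokes resolvent estimate~\cite{AS,AW}. Problem (c) is maximal regularity, which follows from the boundedness of imaginary powers of the Stokes operator~\cite{Ab}. The temperature component solves a Dirichlet problem for the Laplacian.

Let $T$ map $F$ to the list of quantities to be estimated. It commutes with horizontal translations. We regard it as a multiplier $\Op(a)$ between spaces $L^4(\R^2;B)$, where $B$ is an $L^4$-space in $z$ or in $(t,z)$.

For $A$ near the identity, the substitution $x\mapsto Ax$, $v_h\mapsto Av_h$ preserves the divergence constraint and the boundary conditions. It replaces $\Delta_x$ by $\nabla_x\cdot AA^\top\nabla_x$ and $\nabla_xq$ by $AA^\top\nabla_xq$. This is a small perturbation in the norm of the solution class, uniformly in $\lambda$. By a Neumann series, the transformed solution operator is analytic in $A$ with respect to the operator norm. Up to constant matrices that are analytic in $A$, its symbol is $a(A^\top\xi)$.

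The norm of a multiplier bounds the supremum of its symbol, as one sees by testing against vectors in $B$ and its dual. Differentiating at $A=I$ thus shows that $\xi^{\alpha'}\partial^\alpha a$ is bounded whenever $|\alpha'|=|\alpha|\le3$. This is the Mikhlin condition. Lemma~\ref{weights} gives the weighted estimates, and existence follows by density.

Uniqueness follows from these estimates once the density statement is proved. Let $(V,\nabla q)$ belong to one of the weighted solution classes. The multipliers $\chi(\delta\xi)-\chi(\xi/\delta)$ preserve this class and converge strongly to the identity on $\cX$ as $\delta\to0$. We may therefore assume that the horizontal Fourier transform is supported in an annulus. Then $q$ itself can be chosen in the weighted space.

Multiply $(V,q)$ by $\zeta(\delta x)$, where $\zeta$ is a Schwartz function with $\zeta(0)=1$ and with compactly supported Fourier transform. For small $\delta$ the Fourier support stays in a fixed annulus. The velocity acquires the divergence $h=\delta(\nabla\zeta)(\delta x)\cdot v_h$. With $\bar h=\int_0^1h\,dz$, we remove it by subtracting
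\[
\Big(\beta\,\nabla_x\Delta_x^{-1}\bar h,\ \int_0^z(h-\beta\bar h)\,dz'\Big).
\]
This field has divergence $h$, vanishes on $\partial\Omega$, decays rapidly, and is $O(\delta)$ in the weighted solution class. Letting $\delta\to0$ proves density. \hfill$\Box$

\subsection{Proof of Theorem~\ref{linear}}

\emph{Part (i).} By Lemma~\ref{crit}, the symbols $\tilde\chi Q$, $\tilde\chi\widetilde Q$ and $\tilde\chi d$ satisfy the Mikhlin condition. The first two take values in $H^4(\cC)\subset C^2(\overline\cC)$, so Lemma~\ref{weights} gives the bounds on $\cQ$, $\cQ_2$ and $\cA$. The bound on $\cK$ is Lemma~\ref{blochmult}, with $\C^m$ viewed as the constant functions on $\cC$.

The columns of $Q$ and $Q_1$ satisfy the constraints in~\eqref{res0}, which gives admissibility. For $\xi\ne0$ we have $L_\xi Q=Q\Lambda$ and $L_\xi Q_1=E$, up to terms of the form $\nabla_\xi q$. Hence $L_\xi(\rho^2\widetilde Q)+E=Q\Lambda$ up to such terms. This proves the identity in (i) for Schwartz functions with Fourier support in $0<|\xi|<2\rho_0$. Both sides are bounded operators applied to $\nabla\gamma$, so the general case follows by the approximation used above.

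\emph{Part (ii).} The operator $\El-\cQ\cK$ is a first-order perturbation of $\PP\mathsf D\Delta$. By Proposition~\ref{stokes}(b), there is $\lambda_0$ such that its resolvent exists and is $O(|\lambda|^{-1})$ for $\Re\lambda\ge0$ and $|\lambda|\ge\lambda_0$, uniformly in $\varpi$. We claim that
\begin{equation}\label{apriori}
\|\varpi V\|_{L^4}\lesssim\|\varpi F\|_{L^4},\qquad F=(\lambda-\El+\cQ\cK)V,
\end{equation}
for $\Re\lambda\ge0$, $|\lambda|\le\lambda_0$ and all $V$ in the domain. By the method of continuity, the closed right half-plane then lies in the resolvent set, and the resolvent is $O((1+|\lambda|)^{-1})$ there. The standard contour integral for an analytic semigroup gives (ii). By density, it suffices to prove~\eqref{apriori} for rapidly decaying $V$.

For rolls we first split off high transverse frequencies. Let $V^\sharp$ be the part of $V$ with $|\xi_2|\ge R_0$, defined by a smooth cut-off in $\xi_2/R_0$, where $R_0$ is large. This cut-off commutes with $\El$ and annihilates $\cQ\cK$. Let $|\cdot|_j$ denote the $\varpi$-weighted $W^{j,4}$-norm. Proposition~\ref{stokes}(b), applied with $\lambda+1$, and Bernstein's inequality give
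\[
|V^\sharp|_2\lesssim|F|_0+|V^\sharp|_1,\qquad|V^\sharp|_1\lesssim R_0^{-1}|V^\sharp|_2 .
\]
Thus $|V^\sharp|_2\lesssim|F|_0$ for a fixed large $R_0$. For cells we put $V^\sharp=0$.

In both cases $V-V^\sharp$ involves only a compact set of $\xi\in\R^2/\Gamma^*$. Applying the Bloch transform, we find $\check V=a(\lambda,\xi)\check F$, where $a=\cR(\lambda)$ outside the support of $\chi$, and
\[
a=\cR(\lambda)(I-\Pi)+Q(\lambda-\Lambda+\chi)^{-1}Q^\ad\qquad\text{for }|\xi|\le4\rho_0 .
\]
The two expressions agree where $\chi=0$. The matrix $\lambda-\Lambda+\chi$ is invertible for $\Re\lambda\ge0$, because the eigenvalues of $\Lambda$ have negative real part for $\rho>0$ and $\chi(0)=1$. By (D1), (D2) and~\eqref{smooth}, the only possible singularity of $\cR$ in $\Re\lambda\ge0$ is at $\lambda=\rho=0$. Near that point $\cR(\lambda)(I-\Pi)$ is smooth, by Cauchy's formula on the circle defining $\Pi$.

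So $a$ is smooth in $(\lambda,\rho,e)$ near $\xi=0$ and smooth in $(\lambda,\xi)$ elsewhere, as a map from $L^2(\cC)$ to $H^2(\cC)$. A finite partition of unity in $\xi$ and Lemma~\ref{blochmult} give $|V-V^\sharp|_0\lesssim|F|_0$, uniformly on the compact set of $\lambda$. This proves~\eqref{apriori}.

\emph{Part (iii).} The matrices $d(\rho,e)$ form a compact family with spectrum in $\Re\lambda\ge\kappa$. Hence $|e^{-sd}|\lesssim e^{-\kappa s/2}$ for $s\ge0$. By Duhamel's formula, up to three applications of $\rho\partial_\rho$ and $\partial_e$ to $e^{-t\rho^2d}$ produce at most powers of $t\rho^2$. The resulting terms are $O(e^{-\kappa t\rho^2/4})$. Therefore $\xi^\alpha\tilde\chi e^{t\Lambda}$ satisfies the Mikhlin condition with constant $O((1+t)^{-|\alpha|/2})$.

Since $d(\rho,e)-d(0,e)=O(\rho)$, the symbol $\chi(e^{t\Lambda}-e^{-t|\xi|^2d_0})$ obeys the same bounds with an additional factor $\rho$. This gains a factor $(1+t)^{-1/2}$. Finally, $(1-\chi)e^{-t|\xi|^2d_0}$ has Mikhlin constant $O(e^{-ct})$ for some $c>0$, and in this term we let the derivative fall on $f$. Lemma~\ref{weights} completes the proof. \hfill$\Box$

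\begin{thebibliography}{99}\small
\bibitem{AS} T. Abe and Y. Shibata. On a resolvent estimate of the Stokes equation on an infinite layer. \emph{J. Math. Soc. Japan} 55 (2003).
\bibitem{Ab} H. Abels. Boundedness of imaginary powers of the Stokes operator in an infinite layer. \emph{J. Evol. Equ.} 2 (2002).
\bibitem{AW} H. Abels and M. Wiegner. Resolvent estimates for the Stokes operator on an infinite layer. \emph{Differential Integral Equations} 18 (2005).
\bibitem{AR} J. Alexopoulos and B. de Rijk. Nonlinear dynamics of reaction-diffusion wave trains under large and fully nonlocalized modulations. arXiv:2508.08637.
\bibitem{vB} L. von Below. \emph{The Stokes and Navier--Stokes equations in layer domains with and without a free surface}. PhD thesis, TU Darmstadt, 2014.
\bibitem{BL} J. Bergh and J. L\"ofstr\"om. \emph{Interpolation Spaces}. Springer, 1976.
\bibitem{Bu} F. H. Busse. Non-linear properties of thermal convection. \emph{Rep. Prog. Phys.} 41 (1978).
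\bibitem{BC} F. H. Busse and R. M. Clever. Instabilities of convection rolls in a fluid of moderate Prandtl number. \emph{J. Fluid Mech.} 91 (1979).
\bibitem{CN} M. C. Cross and A. C. Newell. Convection patterns in large aspect ratio systems. \emph{Physica D} 10 (1984).
\bibitem{DSSS} A. Doelman, B. Sandstede, A. Scheel and G. Schneider. The dynamics of modulated wave trains. \emph{Mem. Amer. Math. Soc.} 199 (2009).
\bibitem{JNRZ} M. A. Johnson, P. Noble, L. M. Rodrigues and K. Zumbrun. Nonlocalized modulation of periodic reaction diffusion waves: the Whitham equation. \emph{Arch. Ration. Mech. Anal.} 207 (2013).
\bibitem{KW} Y. Kagei and W. von Wahl. The Eckhaus criterion for convection roll solutions of the Oberbeck--Boussinesq equations. \emph{Int. J. Non-Linear Mech.} 32 (1997).
\bibitem{MR} B. Melinand and L. M. Rodrigues. Phase sinks and sources around two-dimensional periodic-wave solutions of reaction-diffusion-advection systems. arXiv:2408.14869.
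\bibitem{Mi} A. Mielke. Mathematical analysis of sideband instabilities with application to Rayleigh--B\'enard convection. \emph{J. Nonlinear Sci.} 7 (1997).
\bibitem{My} T. Miyakawa. The Helmholtz decomposition of vector fields in some unbounded domains. \emph{Math. J. Toyama Univ.} 17 (1994).
\bibitem{NPS} A. C. Newell, T. Passot and M. Souli. The phase diffusion and mean drift equations for convection at finite Rayleigh numbers in large containers. \emph{J. Fluid Mech.} 220 (1990).
\bibitem{R} B. de Rijk. Nonlinear stability and asymptotic behavior of periodic wave trains in reaction-diffusion systems against $C_{\mathrm{ub}}$-perturbations. arXiv:2205.04272.
\bibitem{RS} B. de Rijk and B. Sandstede. Diffusive stability against nonlocalized perturbations of planar wave trains in reaction-diffusion systems. arXiv:1803.09812.
\bibitem{RW} B. de Rijk and J. van Winden. Stability and dynamics of planar fronts in reaction-diffusion systems under nonlocalized perturbations. arXiv:2601.05832.
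\bibitem{SLB} A. Schl\"uter, D. Lortz and F. Busse. On the stability of steady finite amplitude convection. \emph{J. Fluid Mech.} 23 (1965).
\bibitem{S96} G. Schneider. Diffusive stability of spatial periodic solutions of the Swift--Hohenberg equation. \emph{Comm. Math. Phys.} 178 (1996).
\bibitem{S98} G. Schneider. Nonlinear stability of Taylor vortices in infinite cylinders. \emph{Arch. Ration. Mech. Anal.} 144 (1998).
\bibitem{SZ} E. D. Siggia and A. Zippelius. Pattern selection in Rayleigh--B\'enard convection near threshold. \emph{Phys. Rev. Lett.} 47 (1981).
\bibitem{St} E. M. Stein. Note on singular integrals. \emph{Proc. Amer. Math. Soc.} 8 (1957).
\bibitem{Ue} H. Uecker. Diffusive stability of rolls in the two-dimensional real and complex Swift--Hohenberg equation. \emph{Comm. Partial Differential Equations} 24 (1999).
\bibitem{Z} K. Zumbrun. Forward-modulated damping estimates and nonlocalized stability of periodic Lugiato--Lefever waves. \emph{Ann. Inst. H. Poincar\'e C} 41 (2024).
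\end{thebibliography}

\end{document}
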